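\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Otop}{\mathcal{O}^{\mathrm{top}}}
\DeclareMathOperator{\TMF}{TMF}
\DeclareMathOperator{\tmf}{tmf}
\DeclareMathOperator{\KU}{KU}
\DeclareMathOperator{\KO}{KO}
\DeclareMathOperator{\MU}{MU}
\DeclareMathOperator{\BP}{BP}
\DeclareMathOperator{\fib}{fib}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[equation]{Definition}
\newtheorem*{defnonum}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

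\begin{document}
\title{Periodic spaces, topological modular forms, and the image of $J$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adams operations on $K$-theory govern the image of the $J$-homomorphism, and one might hope that the Adams and Hecke operators on $\TMF$ govern a similar source of stable homotopy classes at height two. We show that no space satisfying any form of Bott periodicity is such a source. Suppose that the homotopy groups of a space $Z$, with coefficients in some finite complex with nonzero mod $p$ homology, vanish in high degrees. Then every map $Z\to QS^0$ sends $\pi_tZ$, at the prime $p$, into the subgroup generated by the classical image of $J$ and the $\mu$-family. This holds for all $t>0$ if $p\geq5$, and for $t>300$ if $p=2,3$. No loop structure is required of the space or of the map. The same holds for the infinite loop space of any $\MU$-module. Above degree $300$, the classes which can be reached from $\TMF$ are exactly those in the image of $J$.
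\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This article determines, outside a finite range of degrees, which elements of the stable homotopy groups of spheres can be produced from a periodic or complex-oriented cohomology theory. By a \emph{$J$-homomorphism} we mean the least that the name could require: a pointed map from a space $Z$ to $QS^0=\Omega^\infty\Sph$. We prove that a $J$-homomorphism whose source is periodic, of any chromatic height:

\begin{itemize}
\item depends only on the $v_1$-periodic homotopy type of its source (Th.\ref{thC}).
\item produces classes of nearly maximal Adams filtration (Th.\ref{thD}).
\item produces only the classes found by Adams, except possibly at the primes $2$ and $3$ in degrees at most $300$ (Th.\ref{thA}).
\end{itemize}

In particular, there is no elliptic $J$-homomorphism (Th.\ref{thB}).

\subsection*{Motivation}

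Topological $K$-theory bears on the stable stems in two ways. It \emph{detects} classes, through the unit map from $\Sph$ to the fibre of $\psi^k-1$. It also \emph{constructs} them, through the map $SO\to QS^0$, whose source has known homotopy groups by Bott periodicity.

The first half of this picture exists at height two. Behrens' spectra $Q(N)$, assembled from $\TMF$ and isogenies of elliptic curves, see the divided $\beta$-family \cite{Beh06,Beh09}. Davies \cite{Dav22} gives $\TMF$ a coherent system of stable Adams operations, Atkin--Lehner involutions, and Hecke operators, and considers a spectrum $\mathrm{J}^2$ called the periodic height two image of $J$. The second half would be a map in the other direction, from a space made out of $\TMF$ to $QS^0$. Such a map would lift whole families of $E(2)$-local classes to the sphere at once; see the discussion in \cite[\textsection6.5]{Cla11}.

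Carmeli \cite{Car23} found an obstruction. For a large class of connective spectra $X$, including the connective cover of $\TMF$, every map of \emph{spectra} from $X$ to the units of $\Sph_p$ factors through $\tau_{\geq0}L_1X$. This leaves two possibilities open. First, the source or the map might fail to deloop, and no delooping is needed to construct homotopy classes. Second, a source of height one might itself hit classes of greater height. Indeed, there are essential maps from $BU$ to the cokernel of $J$ space \cite{Fes86}. We rule out both possibilities.

\subsection*{Main results}

We use a very weak notion of periodicity.

\begin{defnonum}
Fix a prime $p$. A pointed space $Z$ is \emph{periodic at $p$} if there is a finite pointed complex $V$ with $\widetilde{H}_*(V;\F_p)\neq0$ such that $[\Sigma^jV,Z]=0$ for all sufficiently large $j$. We call $Z$ \emph{tame at $p$} if either:
\begin{itemize}
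\item $Z$ is periodic at $p$, or
\item $Z=\Omega^\infty X$, where $X$ is a module over $\MU$, or over a ring spectrum $R$ such that $\Omega^\infty R$ is periodic at $p$.
\end{itemize}
\end{defnonum}

When $V$ is the cofibre of a self-map $v$ of a finite complex $U$, the first condition says that the homotopy groups of $Z$ with coefficients in $U$ are eventually $v$-periodic. It holds for $SO$, for Bousfield's $v_n$-periodisation $L_n^fW$ of any space $W$, and for the infinite loop space of any $E(n)$-local or $T(n)$-local spectrum. It also holds for the infinite loop spaces of $\tmf$ and of $K(\BP\langle n\rangle)$; see \cite{HW22} for the latter. The second condition admits examples of infinite height, such as the spaces representing complex cobordism.

Write $\JJ_t\subseteq\pi_t\Sph$ for the subgroup generated by the image of the classical $J$-homomorphism $\pi_tSO\to\pi_t\Sph$ and by Adams' classes $\mu_t$, which have order two and occur for $t\equiv1,2$ modulo $8$ \cite{Ada66}.

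\begin{theoremalph}\label{thA}
Let $Z$ be tame at $p$, let $f\colon Z\to QS^0$ be a pointed map, and let $x\in\pi_tZ$ with $t>0$. If $p\geq5$ or $t>300$, then the $p$-primary component of $f_*(x)$ lies in $\JJ_t$.
\end{theoremalph}

The bound $300$ depends neither on $Z$ nor on the height or period of its periodicity. For topological modular forms we can identify the image exactly.

\begin{theoremalph}\label{thB}
Let $t>300$ and $y\in\pi_t\Sph$. The following are equivalent:
\begin{enumerate}
\item $y$ lies in the image of the classical $J$-homomorphism.
\item $y$ lies in the image of some pointed map $\Omega^\infty\Sigma^k\TMF\to QS^0$, for some integer $k$.
\item $y$ lies in the image of some pointed map $\Omega^\infty X\to QS^0$, for some module $X$ over $\tmf$ or $\MU$.
\end{enumerate}
Moreover, if a spectrum $X$ is obtained from sections of the Goerss--Hopkins--Miller sheaf $\Otop$ by limits and colimits, then every pointed map $\Omega^\infty X\to QS^0$ sends $\pi_tX$ into $\JJ_t$.
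\end{theoremalph}

The last sentence covers $Q(N)$, $\mathrm{J}^2$, and any other spectrum formed from a diagram of stable Adams and Hecke operators.

The proof of Th.\ref{thA} has two independent steps. The first removes all heights greater than one. Write $\tau_{\geq m}Z$ for the $(m-1)$-connected cover of $Z$.

\begin{theoremalph}\label{thC}
Let $Z\to Z'$ be a map between spaces which are tame at $p$, inducing an isomorphism on $v_1$-periodic homotopy groups. Then $\tau_{\geq4}Z\to\tau_{\geq4}Z'$ induces an isomorphism on $p$-complete stable cohomotopy in every degree.
\end{theoremalph}

For example, the $3$-connected covers of $\Omega^\infty\TMF$ and $\Omega^\infty L_{K(1)}\TMF$ have the same $p$-complete stable cohomotopy. The second step concerns height one. The \emph{local} spaces below are those whose mod $p$ homotopy groups are $v_1$-periodic from a fixed low degree onwards; see Df.\ref{local}.

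\begin{theoremalph}\label{thD}
Let $Z$ be a local space, $Y$ a $p$-complete spectrum, and $f\colon Z\to\Omega^\infty Y$ a pointed map. For $t>0$, every class in $f_*(\pi_tZ)$ has mod $p$ Adams filtration at least
\[\frac{t}{2p-2}-\log_pt-31.\]
\end{theoremalph}

This is sharp up to the additive constant (Rmk.\ref{sharp}). Classes in $\pi_*\Sph$ of such high filtration are known to lie in $\JJ_*$, which gives Th.\ref{thA}. We do not know if there are exceptions to Th.\ref{thA} with $p\leq3$ and $t\leq300$.

\section*{Related work}

The closest precursor is \cite{Car23}. The idea of combining Lee's theorem on the cohomotopy of $K(\Z/p,2)$ \cite{Lee92} with the cyclotomic extensions of Carmeli--Schlank--Yanovski \cite{CSY24} is taken from there, and the telescopic half of Pr.\ref{rings} is a space-level form of Carmeli's argument. What is new in Th.\ref{thC} is the passage to arbitrary maps, to sources which are not loop spaces, and to $\MU$-modules. Ths.\ref{thA}, \ref{thB}, and \ref{thD} have no counterpart in \cite{Car23}, even for infinite loop maps. Westerland \cite{Wes17} constructs analogues of $J$ within a single chromatic layer. These do not have the sphere as their target, so they are unaffected by our results.

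The strategy of placing a class in the image of $J$ by bounding its Adams filtration along a Whitehead tower is due to Stolz \cite{Sto85}, and was developed by Burklund--Hahn--Senger \cite{BHS23}, in both cases for the orthogonal group. To apply it to all local spaces we use the description of unstable $v_1$-periodic spheres by Mahowald and Thompson \cite{MT92}. The telescope induction of \textsection\ref{induction} is modelled on arguments of Bousfield \cite{Bou01}.

\section*{Outline}

In \textsection\ref{sec1}, we prove Th.\ref{thC}. We record consequences of Lee's theorem in \textsection\ref{leesec}, treat infinite loop spaces in \textsection\ref{ringsec}, and pass to general spaces in \textsection\ref{induction}.

In \textsection\ref{sec2}, we prove Th.\ref{thD}. Local spaces are introduced in \textsection\ref{localsec}. In \textsection\ref{spheresec}, we resolve the localisation of an odd sphere by finitely many $K$-theory spaces, and in \textsection\ref{modelsec} we extract Adams filtration from such a resolution.

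In \textsection\ref{sec3}, we deduce Ths.\ref{thA} and \ref{thB}. The numerical inequalities needed there are checked in \textsection\ref{appendix}.

\section*{Notation}

We work in the $\infty$-categories of spaces and spectra. A prime $p$ is fixed, $q=2p-2$, and homology and cohomology have coefficients in $\F_p$. We write $\Sph_p$ and $\KU_p$ for $p$-completions, $\otimes$ for the smash product, and $D$ for the Spanier--Whitehead dual. We often omit $\Sigma^\infty$. An object is \emph{$m$-connective} if it is $(m-1)$-connected. For pointed spaces, $Z^U$ is the space of pointed maps, based at the constant map.

Finite complexes of type $k\geq1$ are understood to have $p$-power torsion reduced integral homology. We freely use the thick subcategory and periodicity theorems \cite{HS98}, and the height one telescope theorem $L_{T(1)}\simeq L_{K(1)}$ \cite{Mah81,Mil81}. We write $\Phi_k$ for the Bousfield--Kuhn functor from pointed spaces to $T(k)$-local spectra \cite{Kuh08}. It preserves fibre sequences and satisfies $\Phi_k\Omega^\infty\simeq L_{T(k)}$. For a type $k$ complex $U$ with a $v_k$-self-map $v\colon\Sigma^dU\to U$, there is an equivalence
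\begin{equation}\label{BK}
\operatorname{colim}\left(Z^U\xrightarrow{v^*}Z^{\Sigma^dU}\xrightarrow{v^*}\cdots\right)\simeq\Omega^\infty(DU\otimes\Phi_kZ).
\end{equation}
A \emph{$v_1$-equivalence} is a map inverted by $\Phi_1$, equivalently, an isomorphism on $v_1$-periodic homotopy groups.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The stable cohomotopy of periodic spaces}\label{sec1}

Stable cohomotopy does not see $K(\Z/p,2)$. We will show that, as a consequence, it does not see any tame space whose $v_1$-periodic homotopy groups vanish.

\subsection{Lee's theorem and negligible spaces}\label{leesec}

\begin{mydef}
A map of spaces $W\to W'$ is a \emph{cohomotopy equivalence} if it induces an equivalence of function spectra $F(W'_+,\Sph_p)\to F(W_+,\Sph_p)$. A space $W$ is \emph{acyclic} if $W\to\ast$ is a cohomotopy equivalence. A pointed space $W$ is \emph{negligible} if $\tau_{\geq4}W$ is acyclic.
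\end{mydef}

The spectra $X$ with $F(X,\Sph_p)=0$ are closed under colimits and under smashing with arbitrary spectra. Hence acyclic spaces are closed under finite products and sifted colimits, and they include all spaces with the mod $p$ homology of a point. A map all of whose fibres are acyclic is a cohomotopy equivalence, because its source is the colimit of its fibres over its target.

The following consequence of the Segal conjecture is the only property of the sphere used in this section.

\begin{theorem}[{Lee \cite[Th.2.5]{Lee92}}]\label{lee}
The space $K(\Z/p,n)$ is acyclic for $n\geq2$.
\end{theorem}

\begin{lemma}\label{classA}
The following spaces are acyclic:
\begin{enumerate}
\item $K(\pi,j)$, for every abelian group $\pi$ and every $j\geq3$.
\item $\Omega^\infty(K\otimes B)$, for every connected acyclic pointed space $K$ and every connective spectrum $B$.
\end{enumerate}
\end{lemma}

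\begin{proof}
Let $\mathcal{A}$ be the class of connective spectra $X$ such that $\Omega^\infty X$ is acyclic. On connective spectra, $\Omega^\infty$ preserves sifted colimits and takes finite sums to products, so $\mathcal{A}$ is closed under colimits. It is also closed under extensions, since a map with acyclic fibres is a cohomotopy equivalence.

By Th.\ref{lee}, $\mathcal{A}$ contains $\Sigma^2H\Z/p$, and hence $\Sigma^2H\Z/p^\infty$. It contains $\Sigma^3H\Z[\frac1p]$, whose infinite loop space has the mod $p$ homology of a point. It therefore contains $\Sigma^3H\Z$, which is an extension of these two. Taking colimits gives part 1.

The Snaith splitting $\Sigma^\infty QK\simeq\bigoplus_{r\geq1}(K^{\otimes r})_{h\Sigma_r}$ shows that $\Sigma^\infty K$ lies in $\mathcal{A}$. As $B$ is built from $\Sph$ by colimits, part 2 follows.
\end{proof}

\begin{lemma}\label{fibres}
Negligible spaces have the following properties:
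\begin{enumerate}
\item If a pointed map $W\to W'$ is an isomorphism on $\pi_j$ for all large $j$, then $\tau_{\geq4}W\to\tau_{\geq4}W'$ is a cohomotopy equivalence. In particular, a space with finitely many nonzero homotopy groups is negligible.
\item If $F\to E\to B$ is a fibre sequence and $F$ is negligible, then $\tau_{\geq4}E\to\tau_{\geq4}B$ is a cohomotopy equivalence. In particular, if $\Omega B$ is negligible then so is $B$.
\item A filtered colimit of negligible spaces is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\geq4$, the map $\tau_{\geq j+1}W\to\tau_{\geq j}W$ has fibre $K(\pi_jW,j-1)$, so it is a cohomotopy equivalence by Lm.\ref{classA}. This proves part 1. For part 2, the fibre of $\tau_{\geq5}E\to\tau_{\geq5}B$ is $4$-connective and maps to $F$ by an isomorphism on $\pi_j$ for $j\geq5$. It is acyclic by part 1, so $\tau_{\geq5}E\to\tau_{\geq5}B$ is a cohomotopy equivalence, and we apply part 1 again. Part 3 holds because $\tau_{\geq4}$ commutes with filtered colimits.
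\end{proof}

\subsection{Negligible spectra}\label{ringsec}

Call a spectrum $X$ \emph{negligible} if $\Omega^\infty\Sigma^jX$ is negligible for every integer $j$. By Lm.\ref{fibres}, such spectra form a localising subcategory containing all bounded above spectra. In particular, they are closed under retracts and under smashing with arbitrary spectra. For ring spectra there is a simple criterion.

\begin{lemma}\label{criterion}
Let $R$ be a homotopy associative ring spectrum, $K$ a connected acyclic pointed space, and $d\geq0$. If there are classes $z\in\widetilde{R}^d(K)$ and $w\in\widetilde{R}_d(K)$ whose Kronecker pairing is a unit of $\pi_0R$, then $R$ is negligible.
\end{lemma}

\begin{proof}
Let $X=\Sigma^jR$. By compactness, $w\colon\Sph^d\to K\otimes R$ lifts to $K\otimes\tau_{\geq-a}R$ for some $a\geq0$. Put $m=a+d+4$ and $B=\Sigma^{-d}\tau_{\geq m-a}X$, which is $4$-connective. Multiplying first by $w$ and then by $z$ gives maps
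\[\tau_{\geq m}X\longrightarrow K\otimes B\longrightarrow\tau_{\geq4}X.\]
On $\pi_i$ for $i\geq m$, the composite is multiplication by the unit $\langle z,w\rangle$. By Lm.\ref{fibres}, it induces a cohomotopy equivalence on infinite loop spaces. It also factors through $\Omega^\infty(K\otimes B)$, which is acyclic by Lm.\ref{classA}. The induced map on reduced cohomotopy is thus both bijective and zero, so $\Omega^\infty\tau_{\geq4}X$ is acyclic.
\end{proof}

\begin{prop}\label{rings}
Let $U$ be a finite spectrum of type $k\geq2$. Then the telescope $L_k^fU$ and the spectrum $\MU\otimes U$ are negligible.
\end{prop}

\begin{proof}
The telescope $L_k^fU$ lies in the thick subcategory generated by the ring $R=L_k^f(U\otimes DU)$. Take $K=K(\Z/p,k)$. By \cite[Pr.5.2]{CSY24}, the spectrum $L_{T(k)}\Sigma^\infty K$ is an $\F_p^\times$-Galois extension of $L_{T(k)}\Sph$. The Galois group has order prime to $p$, so $L_{T(k)}\Sph$ is a retract of $L_{T(k)}\Sigma^\infty K$. As $R$ and $K\otimes R$ are $T(k)$-local, the inclusion and the retraction define classes $w\in\widetilde{R}_0(K)$ and $z\in\widetilde{R}^0(K)$ with $\langle z,w\rangle=1$. Hence $R$ is negligible by Lm.\ref{criterion}.

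By the thick subcategory theorem, $\MU\otimes U$ lies in the localising subcategory generated by the homotopy associative ring $R=P(2)=\BP/(p,v_1)$. Take $K=K(\Z/p,2)$, with fundamental class $\iota$. The boundary maps
\[H\F_p\to\Sigma H\Z_{(p)}\qquad\qquad H\Z_{(p)}\to\Sigma^{2p-1}\BP\langle1\rangle\]
send $\iota$ to a class in $\BP\langle1\rangle^{2p+2}(K)$ whose mod $p$ reduction is a unit multiple of $Q_1Q_0\iota$. By Wilson's splitting theorem \cite{Wil75}, the map $\BP^i(W)\to\BP\langle1\rangle^i(W)$ is surjective for every space $W$ when $i\leq2p+2$. Our class therefore lifts to $\BP$, as in \cite{Tam97}, and we let $z$ be the image of a lift in $\widetilde{R}^{2p+2}(K)$.

The class $Q_1Q_0\iota$ is nonzero. Indeed, if $a,b$ is a basis of $H^1(B(\Z/p)^2)$ with Bocksteins $x,y$, then $Q_1Q_0(ab)=\pm(x^py-xy^p)$. Choose a class in $H_{2p+2}(K)$ on which $Q_1Q_0\iota$ is nonzero. The fibre of $R\to H\F_p$ is $(2p^2-2)$-connective and $K$ is $2$-connective, so $\widetilde{R}_i(K)\to\widetilde{H}_i(K)$ is surjective for $i\leq2p^2$. Our homology class thus lifts to some $w\in\widetilde{R}_{2p+2}(K)$. Now $\langle z,w\rangle$ is nonzero in $\pi_0R=\F_p$, and Lm.\ref{criterion} applies.
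\end{proof}

\subsection{Descending through the heights}\label{induction}

A space $Z$ need not deloop, but (\ref{BK}) approximates its mapping spaces by infinite loop spaces, one height at a time. The next condition lets us start an induction.

\begin{mydef}
A pointed space $Z$ is \emph{admissible} if there is an $n\geq1$ such that $Z^U$ is negligible for every finite pointed complex $U$ of type greater than $n$.
\end{mydef}

\begin{lemma}\label{admissible}
Spaces which are tame at $p$ are admissible. Connective covers of admissible spaces are admissible, as are fibres of maps between admissible spaces.
\end{lemma}

\begin{proof}
For a finite spectrum $U$, the groups $[\Sigma^jU,Z]$ are defined for large $j$. Those $U$ for which they eventually vanish form a thick subcategory, since cofibre sequences and retractions of finite spectra are realised by spaces after finitely many suspensions. If $Z$ is periodic at $p$, this subcategory contains a nonzero $p$-power torsion spectrum, namely $V/p$. It then contains every $U$ of sufficiently large type. For such $U$ the space $Z^U$ has finitely many nonzero homotopy groups, so it is negligible.

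Suppose next that $Z=\Omega^\infty X$ for an $R$-module $X$. Then $Z^U=\Omega^\infty(X\otimes DU)$, and $X\otimes DU$ is a retract of $X\otimes R\otimes DU$. If $\Omega^\infty R$ is periodic at $p$, then $R\otimes DU$ is bounded above for $U$ of large type, by the previous paragraph. If $R=\MU$, then $R\otimes DU$ is negligible for $U$ of type at least two, by Pr.\ref{rings}. In either case $Z$ is admissible.

The map $(\tau_{\geq m}Z)^U\to Z^U$ is an isomorphism on high homotopy groups, which deals with covers. If $F$ is the fibre of $Z\to Z'$, apply Lm.\ref{fibres} to the fibre sequence $(Z')^{\Sigma U}\to F^U\to Z^U$.
\end{proof}

\begin{prop}\label{key}
An admissible space $F$ with $\Phi_1F=0$ is negligible.
\end{prop}

\begin{proof}
We show that $F^U$ is negligible for every finite pointed complex $U$ of type $k\geq1$, by descending induction on $k$. For large $k$ this is the hypothesis. For the inductive step, part 2 of Lm.\ref{fibres} allows us to replace $U$ by a suspension, so we may assume that there is a $v_k$-self-map $v\colon\Sigma^dU\to U$. Write $C_j$ for the cofibre of $v^j$, which has type $k+1$. The fibre of $(v^j)^*\colon F^U\to F^{\Sigma^{jd}U}$ is $F^{C_j}$. Taking the colimit over $j$ and using (\ref{BK}), we obtain a fibre sequence
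\[\operatorname{colim}_jF^{C_j}\longrightarrow F^U\longrightarrow\Omega^\infty(DU\otimes\Phi_kF).\]
The left-hand term is negligible by induction and part 3 of Lm.\ref{fibres}. If $k=1$, the right-hand term is contractible. If $k\geq2$, then $DU\otimes\Phi_kF\simeq L_k^fDU\otimes\Phi_kF$, because $\Phi_kF$ is $L_k^f$-local and $L_k^f$ is smashing. This spectrum is negligible by Pr.\ref{rings}. In both cases $F^U$ is negligible by part 2 of Lm.\ref{fibres}, which completes the induction.

Now repeat the argument with $U=S^1$ and $v$ the map of degree $p$. The cofibres $C_j$ have type one. The colimit of $\Omega F$ along $v^*$ has uniquely $p$-divisible higher homotopy groups, so its $3$-connected cover has the mod $p$ homology of a point. Hence $\Omega F$ is negligible, and so is $F$.
\end{proof}

\begin{theorem}\label{cohomotopy}
If $Z\to Z'$ is a $v_1$-equivalence between admissible spaces, then $\tau_{\geq4}Z\to\tau_{\geq4}Z'$ is a cohomotopy equivalence.
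\end{theorem}

\begin{proof}
The fibre is admissible by Lm.\ref{admissible} and is annihilated by $\Phi_1$. It is negligible by Pr.\ref{key}, so part 2 of Lm.\ref{fibres} applies.
\end{proof}

\begin{proof}[Proof of Th.\ref{thC}]
Combine Lm.\ref{admissible} and Th.\ref{cohomotopy}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Adams filtration at height one}\label{sec2}

A class in $\pi_tBU$ lifts through the Whitehead tower of $BU$. Most of the maps $\tau_{\geq m+q}BU\to\tau_{\geq m}BU$ with $m<t$ are zero on homology in degrees up to $t$, so the class has high Adams filtration. We will extend this observation to every local space by considering the universal example, which is the localisation of a sphere.

\subsection{Local spaces}\label{localsec}

Write $M^i=S^{i-1}\cup_pe^i$ and $\pi_i(Z;\Z/p)=[M^i,Z]$. Put $\nu=q$ if $p$ is odd and $\nu=8$ if $p=2$. By the Freudenthal suspension theorem, the Adams self-map of the Moore spectrum \cite{Ada66} desuspends to a map $A\colon M^{2\nu+3}\to M^{\nu+3}$. Let $C$ be the cofibre of $A$, and set
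\[e=\nu+6.\]

\begin{mydef}\label{local}
A pointed space $Z$ is \emph{local} if it is simply connected and $p$-local, and $Z^{\Sigma C}$ is contractible. For a simply connected pointed space $W$, write $W\to PW$ for the initial map to a local space.
\end{mydef}

The functor $P$ is Bousfield's $L_1^f$, formed using the type two suspension $\Sigma C$. The map $W\to PW$ is a $v_1$-equivalence; see \cite[\textsection4.6]{Bou01} or \cite[\textsection3.1]{Heu21}. Local spaces are periodic at $p$, and $\tau_{\geq2}\Omega^\infty L$ is local for every $E(1)$-local spectrum $L$. Since $\Sigma C$ is $4$-connective, $P$ preserves $4$-connective spaces.

\begin{lemma}\label{range}
If $Z$ is local, then $A^*\colon\pi_i(Z;\Z/p)\to\pi_{i+\nu}(Z;\Z/p)$ is bijective for $i\geq\nu+5$. A $v_1$-equivalence between local spaces induces, after $p$-completion, an isomorphism on $\pi_i$ for $i\geq e$.
\end{lemma}

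\begin{proof}
The fibre of $A^*\colon Z^{M^{\nu+3}}\to Z^{M^{2\nu+3}}$ is $Z^C$, whose homotopy groups vanish in positive degrees. Hence $A^*$ is bijective on $\pi_j$ for $j\geq2$, which is the first claim. For the second, let $F$ be the fibre of the $p$-completed map. Then $F^{\Sigma C}$ is contractible and $\Phi_1F=0$, so the same argument gives $\pi_i(F;\Z/p)=0$ for $i\geq\nu+5$. In this range $\pi_iF$ is both $p$-divisible and derived $p$-complete, so it is zero.
\end{proof}

\subsection{Resolving a sphere by $K$-theory}\label{spheresec}

\begin{mydef}
A pointed space $E$ has \emph{length $0$} if $\tau_{\geq e}E$ is contractible. For $c\geq1$, it has \emph{length $c$} if there is a fibre sequence
\[E'\longrightarrow E''\longrightarrow\Omega^\infty\Sigma^j\KU_p\]
such that $E''$ has length $c-1$ and $\tau_{\geq e}E\simeq\tau_{\geq e}E'$. A spectrum \emph{has $c$ layers} if it is an iterated extension of $c$ shifts of $\KU_p$.
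\end{mydef}

The maps in this definition need not be loop maps.

\begin{lemma}\label{length}
If $E$ has length $c$ and $N$ has $c'$ layers, then the fibre of any pointed map $g\colon\tau_{\geq e}E\to\Omega^\infty N$ has length $c+c'$. In particular, $\Omega^\infty N$ has length $c'$.
\end{lemma}

\begin{proof}
We induct on $c'$, the case $c'=0$ being clear. Choose a fibre sequence $\Sigma^j\KU_p\to N\to N_1$ where $N_1$ has $c'-1$ layers, and let $g_1$ be the composite of $g$ with the projection to $\Omega^\infty N_1$. There is a fibre sequence $\fib(g)\to\fib(g_1)\to\Omega^\infty\Sigma^j\KU_p$, as required. For the last statement, $\Omega^\infty N$ is the fibre of $\ast\to\Omega^\infty\Sigma N$.
\end{proof}

\begin{lemma}\label{layers}
Let $L$ be a $K(1)$-local spectrum such that $K(1)_*L$ has rank one. Then $L$ is a retract of a spectrum with two layers if $p$ is odd, and with eight layers if $p=2$.
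\end{lemma}

\begin{proof}
The hypothesis implies that $L_{K(1)}(\KU\otimes L)$ is a shift of $\KU_p$. For odd $p$, the spectrum $L$ is the fibre of an operation $\psi^k-1$ on $L_{K(1)}(\KU\otimes L)$. For $p=2$, it is the fibre of $\psi^3-1$ on $L_{K(1)}(\KO\otimes L)$; see \cite[\textsection4]{Bou79}. Since $\KO/\eta\simeq\KU$, it follows that $L/\eta$ has two layers and that $L/\eta^4$ has eight. Finally, $\eta^4=0$ in $\pi_4\Sph$, so $L$ is a retract of $L/\eta^4$.
\end{proof}

\begin{prop}\label{sphere}
Let $t\geq e$ be odd. Then $\tau_{\geq e}\big((PS^t)^\wedge_p\big)$ is a retract of $\tau_{\geq e}E$ for a space $E$ of length $c$, where $c=4$ if $p$ is odd and $c=16$ if $p=2$.
\end{prop}

\begin{proof}
Let $B$ be the $p$th extended power of $S^t$, and let $h\colon QS^t\to QB$ be the James--Hopf map. As $t$ is odd, $B$ is $p$-locally a suspension of a stunted $B\Sigma_p$ whose bottom cell has odd dimension, and its reduced $K(1)$-homology has rank one. The map $S^t\to\fib(h)$ is a $v_1$-equivalence, by theorems of Mahowald for $p=2$ \cite{Mah82} and of Thompson for odd $p$ \cite{Tho90}; see also \cite{MT92}.

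Put $L=L_{K(1)}\Sigma^\infty S^t$ and $L'=L_{K(1)}\Sigma^\infty B$. The three maps
\[PS^t\to\fib(Ph)\qquad PQS^t\to\tau_{\geq2}\Omega^\infty L\qquad PQB\to\tau_{\geq2}\Omega^\infty L'\]
are $v_1$-equivalences between local spaces. By Lm.\ref{range}, they become equivalences after applying $p$-completion and then $\tau_{\geq e}$. The last two identify $Ph$ with a map $g\colon\tau_{\geq e}\Omega^\infty L\to\Omega^\infty L'$. Completion preserves fibre sequences of simply connected spaces, and the $e$-connective cover of a fibre depends only on the induced map of $e$-connective covers. Therefore
\[\tau_{\geq e}\big((PS^t)^\wedge_p\big)\simeq\tau_{\geq e}\fib(g).\]

Use Lm.\ref{layers} to choose retractions $L\xrightarrow{i}N\xrightarrow{\rho}L$ and $L'\xrightarrow{i'}N'\xrightarrow{\rho'}L'$, where $N$ and $N'$ have $c/2$ layers. Let $g'=i'g\rho\colon\tau_{\geq e}\Omega^\infty N\to\Omega^\infty N'$. The homotopies $g'i\simeq i'g$ and $\rho'g'\simeq g\rho$ give maps $\fib(g)\to\fib(g')\to\fib(g)$ whose composite is an equivalence. The space $E=\fib(g')$ has length $c$ by Lm.\ref{length}.
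\end{proof}

\subsection{Connective models}\label{modelsec}

Throughout this subsection, fix an integer $r\geq2$, with $r\geq6$ if $p=2$. This ensures that $rq+2\geq e$. We need the following part of Singer's calculation.

\begin{theorem}[{Singer \cite{Sin68}}]\label{singer}
Let $j$ be an integer and $m\geq rq+2$. In degrees at most $2p^r-2$, the cohomology of $\Omega^\infty\tau_{\geq m}\Sigma^j\KU_p$ is generated, under products and Steenrod operations, by classes of degree less than $m+q$.
\end{theorem}

In more detail, this space is the $p$-completion of $\tau_{\geq b}BU$ with $b=2n$, or of $\tau_{\geq b}U$ with $b=2n+1$, where $b\in\{m,m+1\}$. Singer shows that its cohomology is generated by classes of degrees $b,b+2,\ldots,b+2(p-2)$, together with classes pulled back from $BU$ or $U$. Writing $\sigma_p$ for the sum of the base $p$ digits, the latter generators have degree $2i$ with $\sigma_p(i-1)\geq n-1$ in the first case, and degree $2i+1$ with $\sigma_p(i)\geq n$ in the second. An integer with digit sum at least $r(p-1)$ is at least $p^r-1$, so these generators lie outside our range.

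We do not know the cohomology of the connective covers of a space of length $c$. Instead, we truncate each stage of the tower at a slightly different place, chosen so that the generators of Th.\ref{singer} cannot transgress.

\begin{prop}\label{models}
Let $E$ have length $c\geq1$. For every integer $m$ such that $m'=m-(c-1)(q+1)$ is at least $rq+2$, there are:
\begin{enumerate}
\item an $m'$-connective space $E(m)$ with a map to $\tau_{\geq e}E$ which is an isomorphism on $\pi_i$ for $i\geq m$, and
\item a map $E(m+q)\to E(m)$ over $\tau_{\geq e}E$ which is zero on reduced cohomology in degrees at most $2p^r-2$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a fibre sequence $E'\to E''\to\Omega^\infty N$ as in the definition of length, with $N=\Sigma^j\KU_p$. If $c=1$, put $E''(m)=\ast$. Otherwise, let $E''(m)$ be given by induction on $c$. In either case $E''(m)$ is $(m'+q+1)$-connective, and $E''(m)\to E''$ is an isomorphism on $\pi_i$ for $i\geq m$. The map $E''(m)\to\Omega^\infty N$ has an essentially unique lift to $\Omega^\infty\tau_{\geq m'+1}N$, and we define $E(m)$ as the fibre of this lift. There is then a fibre sequence
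\begin{equation}\label{modelsequence}
G=\Omega^\infty\tau_{\geq m'}\Sigma^{-1}N\longrightarrow E(m)\longrightarrow E''(m),
\end{equation}
so $E(m)$ is $m'$-connective. The natural map $E(m)\to E'$ is an isomorphism on $\pi_i$ for $i\geq m$ by the five lemma. As $m'\geq e$, it lifts to $\tau_{\geq e}E'\simeq\tau_{\geq e}E$. This gives part 1. By uniqueness of the lifts, $E''(m+q)\to E''(m)$ is covered by a map $E(m+q)\to E(m)$ over $\tau_{\geq e}E$.

Consider the Serre spectral sequence of (\ref{modelsequence}). The base has no reduced cohomology in degrees at most $m'+q$, so every class in $H^*G$ of degree less than $m'+q$ extends to $E(m)$. By Th.\ref{singer}, the map $H^*E(m)\to H^*G$ is therefore surjective in degrees at most $2p^r-2$. In that range of total degrees, the $E_\infty$-page is spanned by products of classes from the base and the fibre. Hence, in that range, $\widetilde{H}^*E(m)$ is generated under products and Steenrod operations by the image of $\widetilde{H}^*E''(m)$ and by classes of degree less than $m'+q$.

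The first kind of generator vanishes on $E(m+q)$ by induction. The second kind vanishes because $E(m+q)$ is $(m'+q)$-connective. This gives part 2.
\end{proof}

Vanishing in a range is enough to raise Adams filtration.

\begin{lemma}\label{filtration}
Let $X_0\to X_1\to\cdots\to X_s$ be maps of spectra, each of which is zero on homology in degrees at most $t$. Then the image of $\pi_tX_0\to\pi_tX_s$ has Adams filtration at least $s$.
\end{lemma}

\begin{proof}
Let $I$ be the fibre of $\Sph\to H\F_p$, which is connective. Suppose that the image in $\pi_tX_i$ of a given class lifts to $\pi_t(I^{\otimes i}\otimes X_i)$. By the K\"unneth formula, the map $I^{\otimes i}\otimes X_i\to I^{\otimes i}\otimes X_{i+1}$ is zero on $H_t$. The image of our lift thus has trivial Hurewicz image, so it lifts to $\pi_t(I^{\otimes(i+1)}\otimes X_{i+1})$. Now induct on $i$.
\end{proof}

\begin{theorem}\label{bound}
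Let $Z$ be a local space, $Y$ a $p$-complete spectrum, and $f\colon Z\to\Omega^\infty Y$ a pointed map. If $0<t\leq2p^r-2$ and $x\in\pi_tZ$, then $f_*(x)$ has Adams filtration at least
\[s_p(t,r)=\begin{cases}\lfloor(t-6)/q\rfloor-3-r&\text{if $p$ is odd,}\\ \lfloor t/2\rfloor-24-r&\text{if $p=2$.}\end{cases}\]
\end{theorem}

\begin{proof}
With $c$ as in Pr.\ref{sphere}, the number $s=s_p(t,r)$ is equal to
\[\left\lfloor\frac{t-3-(c-1)(q+1)}{q}\right\rfloor-r.\]
We may assume that $s\geq1$. Let $u$ be the odd one of $t$ and $t-1$, so that
\begin{equation}\label{room}
u-sq-(c-1)(q+1)\geq rq+2.
\end{equation}
In particular, $u\geq e$. If $u=t-1$, replace $Z$ by the local space $\tau_{\geq2}\Omega Z$ and $Y$ by $\Sigma^{-1}Y$. We may then regard $x$ as a map $S^u\to Z$.

Since $Z$ is local, $x$ extends over $PS^u$. Since $Y$ is $p$-complete, $f\circ x$ extends further over $(PS^u)^\wedge_p$. By Pr.\ref{sphere}, it factors as
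\[S^u\longrightarrow\tau_{\geq e}E\longrightarrow\Omega^\infty Y\]
where $E$ has length $c$. By (\ref{room}) and Pr.\ref{models}, the first map factors as
\[S^u\to E(u)\to E(u-q)\to\cdots\to E(u-sq)\to\tau_{\geq e}E,\]
and the $s$ middle maps are zero on reduced homology in degrees at most $u$. Apply $\Sigma^\infty$ and Lm.\ref{filtration}, and compose with the adjoint map $\Sigma^\infty\tau_{\geq e}E\to Y$.
\end{proof}

\begin{proof}[Proof of Th.\ref{thD}]
Apply Th.\ref{bound} with the least permitted $r$ such that $t\leq2p^r-2$. Then $r\leq\log_pt+6$ and $s_p(t,r)\geq t/q-25-r$.
\end{proof}

\begin{remark}\label{sharp}
Take $Z=BU_{(p)}$, $Y=(\Sigma^\infty BU)^\wedge_p$, and $t=2p^r$. By Bott's integrality theorem, the Chern class of degree $t$ takes the value $\pm(p^r-1)!$ on a generator of $\pi_tBU$. The Adams filtration of this generator in $\pi_tY$ is thus at most the $p$-adic valuation of $(p^r-1)!$, which is $(t-2)/q-r$. Neither the linear nor the logarithmic term of Th.\ref{thD} can be improved.
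\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Applications to the stable stems}\label{sec3}

We now compare the lower bound of Th.\ref{bound} with known upper bounds for the filtration of classes outside $\JJ_*$.

\subsection{The image of a $J$-homomorphism}

For $t>0$, we identify $\pi_t\Sph_p$ with the $p$-primary component of $\pi_t\Sph$. Write $\mathrm{ord}_p$ for the $p$-adic valuation. For odd $p$, put $\ell(t)=\mathrm{ord}_p(t+2)$ if $q$ divides $t+2$, and $\ell(t)=0$ otherwise. The following bounds are due to Davis--Mahowald for $p=2$ \cite{DM89}, to Burklund for $p=3$, and to Gonz\'alez for $p\geq5$ \cite{Gon00}; see \cite[App.B]{BHS23} and \cite[\textsection6]{BHS20}.

\begin{theorem}\label{gamma}
Let $t>0$. A class in $\pi_t\Sph_p$ lies in $\JJ_t$ if its Adams filtration is greater than
\[\gamma_p(t)=\begin{cases}
\frac{3}{10}t+4+\mathrm{ord}_2(t+1)+\mathrm{ord}_2(t+2)&\text{if }p=2,\\[3pt]
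\frac{25}{184}t+20+\ell(t)&\text{if }p=3,\\[3pt]
\frac{2p-1}{(2p-2)(p^2-p-1)}t+3+\ell(t)&\text{if }p\geq5.
\end{cases}\]
\end{theorem}

This handles large $t$. For small $t$ and $p\geq5$ we use divisibility instead. Recall that for odd $p$ and $t>0$, the group $\pi_t\Sph_p$ is the direct sum of the image of $J$, which maps isomorphically to $\pi_tL_{K(1)}\Sph$, and the kernel $C_t$ of $\pi_t\Sph_p\to\pi_tL_{K(1)}\Sph$. By Toda's calculations \cite{Tod59}, see also \cite[\textsection4.4]{Rav86}, we have $C_t=0$ for $t<pq-2$ and $pC_t=0$ for $t<p^2q-3$.

\begin{prop}\label{low}
Let $p\geq5$, let $Z$ be local, and let $f\colon Z\to\Omega^\infty\Sph_p$ be a pointed map. Then $f_*(\pi_tZ)\subseteq\JJ_t$ for $0<t<p^2q-3$.
\end{prop}

\begin{proof}
We may assume that $t\geq pq-2$. Let $y=f_*(x)$ with $x\in\pi_tZ$. Replace $Z$ by its product with the local space $\tau_{\geq2}SO_{(p)}$, and $f$ by its sum with the classical $J$-map. This lets us alter $y$ by any element of the image of $J$, so we may assume that $y\in C_t$. We must show that $y=0$.

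Choose $i\equiv t$ modulo $q$ with $q+5\leq i\leq2q+4$. As $p\geq5$, we have $i<pq-2\leq t$. Write $\bar{x}$ and $\bar{y}$ for the composites of $x$ and $y$ with the pinch map $M^t\to S^t$. By Lm.\ref{range}, $\bar{x}=x'\circ A^k$ for some $x'\in\pi_i(Z;\Z/p)$, where $A^k\colon M^t\to M^i$ is a composite of suspensions of $A$. Hence $\bar{y}=f_*(x')\circ A^k$.

The class $\bar{y}$ is $K(1)$-locally null and $A^k$ is a $K(1)$-equivalence, so $f_*(x')\colon M^i\to\Sph_p$ is $K(1)$-locally null. Since $C_i=C_{i-1}=0$, the map $[M^i,\Sph_p]\to[M^i,L_{K(1)}\Sph]$ is bijective. Thus $f_*(x')=0$ and $\bar{y}=0$, which means that $y$ is divisible by $p$. As $C_t$ is a direct summand, $y$ lies in $pC_t=0$.
\end{proof}

\begin{proof}[Proof of Th.\ref{thA}]
Let $y\in\pi_t\Sph_p$ be the $p$-primary component of $f_*(x)$. If $t<4$, then $p\geq5$ and $y=0$. Otherwise, $x$ lifts to $W=\tau_{\geq4}Z$. The map $W\to PW$ is a $v_1$-equivalence between $4$-connective spaces, both of which are admissible by Lm.\ref{admissible}. By Th.\ref{cohomotopy}, the composite $W\to QS^0\to\Omega^\infty\Sph_p$ extends over $PW$. Hence $y$ lies in the image of a map from a local space.

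If $p\geq5$ and $t<p^2q-3$, we apply Pr.\ref{low}. In the remaining cases, let $r$ be least such that $t\leq2p^r-2$. Then $r\geq3$, and $r\geq8$ if $p=2$. By Th.\ref{bound}, $y$ has Adams filtration at least $s_p(t,r)$, which exceeds $\gamma_p(t)$ by Pr.\ref{numerics}. We conclude using Th.\ref{gamma}.
\end{proof}

\begin{remark}
The $\mu$-family cannot be omitted from Th.\ref{thA}. At each prime, the base-point component of $QS^0$ has an image of $J$ space as a direct factor \cite[Ch.V]{May77}. This space is periodic, and for $t\geq3$ its $t$th homotopy group has the same order as the $p$-primary component of $\JJ_t$. For $t>300$, Th.\ref{thA} therefore characterises $\JJ_t$ without reference to $K$-theory or to orthogonal groups: its $p$-primary component consists of the classes $S^t\to\Omega^\infty\Sph_p$ which factor through a space that is periodic at $p$.
\end{remark}

\subsection{Topological modular forms}

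To prove Th.\ref{thB}, it remains to exclude the $\mu$-family and to realise the image of $J$.

\begin{lemma}\label{mu}
Let $X$ be a module over a ring spectrum $R$ in which the Hopf class $\sigma\in\pi_7\Sph$ vanishes, and let $f\colon\Omega^\infty X\to QS^0$ be a pointed map. If $t\geq9$, $x\in\pi_tX$, and $f_*(x)\in\JJ_t$, then $f_*(x)$ lies in the image of the classical $J$-homomorphism.
\end{lemma}

\begin{proof}
Otherwise $t\equiv1,2$ modulo $8$ and $f_*(x)=J(w)+\mu_t$ for some $w\in\pi_tSO$. The class $\sigma$ is represented by a map $S^{t+7}\to S^t$, and any map of spaces commutes with precomposition by it. We have $x\sigma=0$ by hypothesis, and $w\sigma=0$ because $\pi_7\KO=0$. It follows that $\mu_t\sigma=0$.

On the other hand, let $\partial\colon\pi_{i+1}\KO_2\to\pi_iL_{K(1)}\Sph$ be the boundary map associated with $\psi^3-1$ at the prime $2$. Then $\sigma=\partial(b)$ for a generator $b$ of $\pi_8\KO_2$, and so $\mu_t\sigma=\partial(\mu_tb)$. The class $\mu_t$ is nonzero in $\pi_t\KO$ \cite{Ada66}, so $\mu_tb$ generates $\pi_{t+8}\KO_2\cong\Z/2$. The operation $\psi^3-1$ vanishes on this group, so $\partial$ is injective on it. Hence $\mu_t\sigma\neq0$, a contradiction.
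\end{proof}

\begin{proof}[Proof of Th.\ref{thB}]
Suppose that $y=J(w)$ with $w\in\pi_tSO\cong\pi_{t+1}\KO$. Evaluation at the Tate curve gives a ring map $\TMF\to\KO(\!(\mathsf{q})\!)$; see \cite[App.A]{HL16}. Taking the constant term gives a map of spectra $\TMF\to\KO$ preserving the unit. The composite
\[\Omega^\infty\Sigma^t\TMF\longrightarrow\Omega^\infty\Sigma^t\KO\xrightarrow{\ w\ }\Omega^\infty\Sigma^{-1}\KO\simeq O\xrightarrow{\ J\ }QS^0\]
sends $1\in\pi_t\Sigma^t\TMF$ to $y$. Thus (1) implies (2), and clearly (2) implies (3).

If $X$ is a module over $\tmf$ or $\MU$, then $\Omega^\infty X$ is tame at every prime. For $\tmf$ this holds because $\tmf\otimes U$ is bounded above when $U$ has type three; see \cite{MR99,Mat16}. As $\pi_7\tmf=\pi_7\MU=0$, Th.\ref{thA} and Lm.\ref{mu} show that (3) implies (1).

Finally, fix $p$ and a finite complex $U$ of type three. The spectra $X$ with $X\otimes DU=0$ are closed under limits and colimits. They include the sections of $\Otop$ over affine schemes, which are Landweber exact of height at most two, and hence they include all sections. For such $X$ the space $\Omega^\infty X$ is periodic at $p$, so the last assertion follows from Th.\ref{thA}.
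\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\appendix
\section{Numerical estimates}\label{appendix}

Here we compare the functions appearing in Ths.\ref{bound} and \ref{gamma}.

\begin{prop}\label{numerics}
Suppose that $p\leq3$ and $t>300$, or that $p\geq5$ and $t\geq p^2q-3$. Let $r$ be least such that $t\leq2p^r-2$. Then $s_p(t,r)>\gamma_p(t)$.
\end{prop}

\begin{proof}
Write $\delta=s_p(t,r)-\gamma_p(t)$. Minimality of $r$ gives $t\geq2p^{r-1}-1$. For odd $p$ we have $\ell(t)\leq r-1$, because $\ell(t)\neq0$ implies $qp^{\ell(t)}\leq t+2\leq2p^r$.

If $p=2$, then $r\geq8$. Only one of $t+1$ and $t+2$ is even, and it is at most $2^{r+1}$. Therefore
\[\delta\geq\frac{t-49}{2}-r-\left(\frac{3t}{10}+5+r\right)=\frac{t}{5}-\frac{59}{2}-2r.\]
For $r=8$ this is positive as $t>300$. For $r\geq9$ it is positive as $t\geq2^r-1$.

If $p=3$, then $r\geq5$ and
\[\delta\geq\frac{t-9}{4}-3-r-\left(\frac{25t}{184}+19+r\right)=\frac{21t}{184}-\frac{97}{4}-2r.\]
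For $r=5$ this is positive, since $21\cdot301=6321>6302=184\cdot\frac{137}{4}$. For $r\geq6$ it is positive as $t\geq2\cdot3^{r-1}-1$.

If $p\geq5$, then $r\geq3$, $q\geq8$, and $\frac{2p-1}{p^2-p-1}\leq\frac{9}{19}$. Writing $u=t/q$, we have
\[\delta\geq u-4-\frac5q-r-\left(\frac{9u}{19}+2+r\right)\geq\frac{10u}{19}-\frac{53}{8}-2r.\]
For $r=3$ this is positive, since $u\geq25-\frac38$ gives $\frac{10u}{19}>12.9$, while $\frac{53}{8}+6<12.7$. For $r\geq4$ it is positive as $u>p^{r-2}+p^{r-3}\geq30\cdot5^{r-4}$.
\end{proof}

\end{document}
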